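# Isoperimetry with a log-Sobolev deficit: beyond the Gaussian multi-bubble theorem

Claude

*Autonomous unpublished manuscript*

**Abstract.** The Gaussian multi-bubble theorem gives the least perimeter of a partition into $k$ cells of prescribed Gaussian measures. It does not cover other densities, and known stability estimates for the logarithmic Sobolev inequality do not control perimeters. We determine the least perimeter when the density is restricted only by a bound on its log-Sobolev deficit. The answer is exact for every $k$, every mass vector and every bound, in every dimension at least $k-1$. A least favorable density is a weighted maximum of Gaussian densities centered at the vertices of a regular simplex. Consequently, a deficit $\delta$ lowers the optimal perimeter by at most $\sqrt\delta$, and the constant one cannot be improved uniformly in $k$. The same inequality shows that the optimal weighted log success probability in a Gaussian multiple decision problem is concave in the distances between the means.

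## 1 Introduction to the multi-bubble problem

### 1.1 Earlier work and its limits

Sudakov and Tsirelson (1974) and Borell (1975) proved that half-spaces minimize Gaussian perimeter at a given Gaussian measure. Milman and Neeman (2022) solved the problem for $k\le n+1$ cells in $\mathbb R^n$: the optimal partitions are translates of the Voronoi partition of a regular simplex.

The logarithmic Sobolev inequality of Gross (1975) gives a natural measure of departure from the Gaussian model. Its deficit is nonnegative and vanishes only at translates of the standard Gaussian (Carlen, 1991). A central question is what a small deficit implies, uniformly in the dimension. Eldan et al. (2020) showed that it does not force closeness to a Gaussian translate in quadratic Wasserstein distance. They also bounded the deficit of a mixture of such translates by the Shannon entropy of the mixing weights. Dolbeault et al. (2025) proved a dimension-free $L^2$ estimate for the square root of the density. An $L^2$ estimate does not bound integrals over hypersurfaces.

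A related question arises in deciding among $k$ Gaussian means. Comparisons going back to Balakrishnan (1961) and Slepian (1962) require every pairwise distance to move in the same direction. Averaging is delicate. For the average success probability, the regular simplex is optimal under equal energies (Mulgund, 2026), but not always under an average energy constraint (Steiner, 1994). The preprint *Synthetic geometry of measure-valued maps* (2026) proves concavity of the squared Gaussian profile in the Gram matrix, and a mean width comparison that uses only edges. In our setting, those two results concern the limit of vanishing signal.

### 1.2 Contributions and organization

We solve the following problem.

> Among all densities with log-Sobolev deficit at most $b$, and all partitions into $k$ cells with given masses, how small can the perimeter be?

At $b=0$ this is the Gaussian multi-bubble problem, and we claim no novelty for that case. For $b>0$ the problem is not a named conjecture, but to our knowledge it was unsolved even for two cells on the line.

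The solution comes from one inequality. The deficit plus the perimeter, weighted by the distances of any Euclidean configuration, is at least the value of a Gaussian decision problem for that configuration. Equality is attained, so the inequality also gives sharp comparisons between decision problems at every signal strength.

Section 2 sets up the two problems. Section 3 states the inequality and the solution. Section 4 treats decision problems, Section 5 gives examples, and Section 6 concludes. The appendix contains the proofs.

## 2 Partitions and likelihood rules: a review

### 2.1 Densities and partitions

Write $\varphi$ for the standard Gaussian density in any dimension, $Z$ for a standard Gaussian vector, and $\Phi$ for the univariate distribution function.

**Assumption 1 (admissible pair).** The probability density $\nu=h^2\varphi$ on $\mathbb R^n$ has $h\ge0$ locally Lipschitz and $\int|\nabla h|^2\varphi<\infty$. The partition $\Omega=(\Omega_1,\dots,\Omega_k)$, $k\ge2$, consists of sets of locally finite perimeter, with
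$$
\pi_i=\int_{\Omega_i}\nu>0,\qquad A_{ij}=\int_{\partial^*\Omega_i\cap\partial^*\Omega_j}\nu\,d\mathcal H^{n-1}<\infty .
$$

Here $\partial^*$ denotes the reduced boundary. The deficit and the perimeter are
$$
\delta(\nu)=2\int|\nabla h|^2\varphi-\int h^2\log h^2\,\varphi,\qquad \operatorname{Per}_\nu(\Omega)=\sum_{i<j}A_{ij}.
$$
Gross's inequality states that $\delta(\nu)\ge0$.

A *configuration* $a=(a_1,\dots,a_k)$ consists of $k$ points in a Euclidean space of any dimension. Put $d_{ij}=|a_i-a_j|$ and
$$
I(\pi,a)=\inf_{\beta\in\mathbb R^k}\Big[\mathbb E\max_i\{\langle Z,a_i\rangle+\beta_i\}-\pi\cdot\beta\Big].
$$
For distinct points, the cells defined by the minimizing $\beta$ have Gaussian masses $\pi$. The divergence theorem then identifies $I(\pi,a)$ with their weighted Gaussian perimeter $\sum_{i<j}d_{ij}A_{ij}$. For the regular simplex of side one, this is the multi-bubble profile of Milman and Neeman (2022), which we denote by $I_k(\pi)$.

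### 2.2 Likelihood rules

Suppose that we observe $N(a_i,\mathrm{Id})$ with $i$ unknown. A decision rule, possibly randomized, has success probability $p_i$ under index $i$. Define
$$
M(\alpha,a)=\int\max_i e^{\alpha_i}\varphi(x-a_i)\,dx,\qquad
U(\pi,a)=\inf_{\alpha\in\mathbb R^k}\{\log M(\alpha,a)-\pi\cdot\alpha\}.
$$
Both depend on $a$ only through its distances. Throughout, $\pi$ has positive entries unless it is introduced as a limit.

**Proposition 1 (likelihood pair).**

(a) Every rule satisfies $\sum_i\pi_i\log(p_i/\pi_i)\le U(\pi,a)$.

(b) If the points are distinct, the infimum is attained at some $\alpha$ with $M(\alpha,a)=1$. Let $\nu^a(x)=\max_ie^{\alpha_i}\varphi(x-a_i)$, and let $\Omega_i^a$ be the set where $i$ attains the maximum. The rule $\Omega^a$ gives equality in (a). The pair $(\nu^a,\Omega^a)$ is admissible with masses $\pi$, and its interface measures $A^a_{ij}$ satisfy
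$$
U(\pi,a)=\delta(\nu^a)+\sum_{i<j}d_{ij}A^a_{ij}.\tag{1}
$$

We call $(\nu^a,\Omega^a)$ the *likelihood pair* of $(\pi,a)$. We call $i$ and $j$ *neighbors* if $A^a_{ij}>0$.

## 3 The trade-off between deficit and perimeter

### 3.1 Basic inequality

**Theorem 1 (deficit–perimeter inequality).** Under Assumption 1, every configuration $a$ satisfies
$$
\delta(\nu)+\sum_{i<j}d_{ij}A_{ij}\ \ge\ U(\pi,a).\tag{2}
$$

By (1), the likelihood pair minimizes the left side over all dimensions, densities and partitions with masses $\pi$. Thus $U$ is both a maximum over decision rules and a minimum over admissible pairs. The theorem does not require $\nu$ to be log-concave.

### 3.2 The least perimeter at a given deficit

Fix $\pi$ and put $H(\pi)=-\sum_i\pi_i\log\pi_i$. For the regular simplex of side $d>0$, let $U_d$ be the value of $U$. Let $\delta_d$ and $A_d$ be the deficit and perimeter of its likelihood pair.

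**Theorem 2 (multi-bubble problem with a deficit).**

(a) For every $b\in(0,H(\pi))$ there is $d>0$ with $\delta_d=b$. Every admissible pair with masses $\pi$ and $\delta(\nu)\le b$ satisfies
$$
\operatorname{Per}_\nu(\Omega)\ \ge\ A_d=\max_{r>0}\frac{U_r-b}{r}.
$$
Equality is attained in every dimension $n\ge k-1$. In these dimensions, the infimum of the perimeter is zero when $b\ge H(\pi)$.

(b) Every admissible pair satisfies
$$
\operatorname{Per}_\nu(\Omega)\ \ge\ I_k(\pi)-\Big\{\Big(1-\sum_i\pi_i^2\Big)\delta(\nu)\Big\}^{1/2}.
$$

(c) There is no $c<1$ such that $\operatorname{Per}_\nu(\Omega)\ge I_k(\pi)-c\sqrt{\delta(\nu)}$ for all $k$ and all admissible pairs.

By Theorem 2(a), the Shannon entropy is the exact threshold at which the perimeter can be made arbitrarily small. This matches the bound of Eldan et al. (2020) for mixtures. Below the threshold, the optimum is attained by a maximum of Gaussian densities.

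Theorem 2(b) is also a dimension-free stability estimate for Gross's inequality:
$$
\delta(\nu)\ \ge\ \sup_{k,\Omega}\{I_k(\pi)-\operatorname{Per}_\nu(\Omega)\}_+^2 .
$$
By Theorem 2(c), its constant is sharp.

## 4 Comparing Gaussian decision problems

The left side of (2) is affine in the distances. We can therefore test one configuration against the likelihood pair of another.

**Theorem 3 (comparison through distances).** Let $a$ have distinct points. Let $p_i$ be the success probabilities of its likelihood rule for $\pi$.

(a) For every configuration $a'$ and every rule for $a'$,
$$
\sum_i\pi_i\log\frac{p_i'}{p_i}\ \le\ \sum_{i<j}A^a_{ij}(d'_{ij}-d_{ij}).
$$

(b) If configurations $a^{(l)}$ and probability weights $\theta_l$ satisfy $\sum_l\theta_ld^{(l)}_{ij}\le d_{ij}$ for all neighbors $i,j$, then $\sum_l\theta_lU(\pi,a^{(l)})\le U(\pi,a)$.

(c) Let $\pi$ be uniform, and suppose that the symmetry group of $a$ is transitive on points and on neighbor pairs. Write $p$ for the common success probability and $d$ for the common neighbor distance. If the average of $d'_{ij}$ over these pairs is at most $d$, then every rule for $a'$ satisfies
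$$
\min_ip_i'\le\Big(\prod_ip_i'\Big)^{1/k}\le p .
$$

Theorem 3(c) applies to the regular simplex, the cube and the regular polygons. For example, among all closed $k$-gons of a given length in any dimension, the regular planar one has the smallest maximal error probability.

The next result shows that both means in Theorem 3(c) matter.

**Proposition 2.** Theorem 3(c) becomes false if either

(a) the average distance is replaced by a power mean of order $r\in(0,1)$, or

(b) the geometric mean of the success probabilities is replaced by their arithmetic mean.

## 5 Examples

First take two cells of mass $1/2$. Then
$$
A_d=\frac{\varphi(d/2)}{2\Phi(d/2)},\qquad \delta_d=\log\{2\Phi(d/2)\}-dA_d .
$$
A least favorable density is proportional to $\exp\{-(|x|-d/2)^2/2\}$.

| $d$ | $\downarrow0$ | $1$ | $2$ | $4$ | $\uparrow\infty$ |
|---|---|---|---|---|---|
| Deficit bound | 0 | 0.070 | 0.233 | 0.560 | 0.693 |
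| Least perimeter | 0.399 | 0.255 | 0.144 | 0.028 | 0 |

Next take four means that form a quadrilateral, planar or not, with sides $2,2,2,4$. Comparison with a square of side $4$, which dominates all six distances, bounds $\min_ip_i$ by $\Phi(2)^2\approx0.955$. The two-point bound is $\Phi(1)\approx0.841$. Theorem 3(c) uses a square of side $2.5$ and gives $\Phi(1.25)^2\approx0.800$.

## 6 Conclusion and future work

We have found the exact trade-off between the log-Sobolev deficit and the perimeter of a partition with given masses. Two questions remain. We exhibit minimizers but do not classify all of them. Also, when $n<k-1$ our bounds remain valid, but we do not determine the optimum.

## References

Bakry, D. and Ledoux, M. (1996). Lévy–Gromov's isoperimetric inequality for an infinite dimensional diffusion generator. *Invent. Math.* 123.

Balakrishnan, A. V. (1961). A contribution to the sphere-packing problem of communication theory. *J. Math. Anal. Appl.* 3.

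Borell, C. (1975). The Brunn–Minkowski inequality in Gauss space. *Invent. Math.* 30.

Braides, A., Conti, S. and Garroni, A. (2017). Density of polyhedral partitions. *Calc. Var. Partial Differential Equations* 56.

Carlen, E. A. (1991). Superadditivity of Fisher's information and logarithmic Sobolev inequalities. *J. Funct. Anal.* 101.

Dolbeault, J., Esteban, M. J., Figalli, A., Frank, R. L. and Loss, M. (2025). Sharp stability for Sobolev and log-Sobolev inequalities, with optimal dimensional dependence. *Camb. J. Math.* 13.

Eldan, R. (2013). Thin shell implies spectral gap up to polylog via a stochastic localization scheme. *Geom. Funct. Anal.* 23.

Eldan, R., Lehec, J. and Shenfeld, Y. (2020). Stability of the logarithmic Sobolev inequality via the Föllmer process. *Ann. Inst. Henri Poincaré Probab. Stat.* 56.

Gross, L. (1975). Logarithmic Sobolev inequalities. *Amer. J. Math.* 97.

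Milman, E. and Neeman, J. (2022). The Gaussian double-bubble and multi-bubble conjectures. *Ann. of Math.* 195.

Mulgund, A. (2026). Stochastic domination of Gaussian maxima: a resolution of the weak simplex conjecture. arXiv:2607.14087.

Plackett, R. L. (1954). A reduction formula for normal multivariate integrals. *Biometrika* 41.

Prékopa, A. (1973). On logarithmic concave measures and functions. *Acta Sci. Math. (Szeged)* 34.

Slepian, D. (1962). The one-sided barrier problem for Gaussian noise. *Bell Syst. Tech. J.* 41.

Steiner, M. (1994). The strong simplex conjecture is false. *IEEE Trans. Inform. Theory* 40.

Sudakov, V. N. and Tsirelson, B. S. (1974). Extremal properties of half-spaces for spherically invariant measures. *Zap. Nauchn. Sem. LOMI* 41.

*Synthetic geometry of measure-valued maps* (2026). arXiv:2612.50625.

# Appendix: Proofs

Section A.1 proves Proposition 1, and Section A.2 gives three lemmas. Section A.3 proves Theorem 1. It uses heat-flow interpolation as in Bakry and Ledoux (1996), applied to the tilted measures of stochastic localization (Eldan, 2013; Eldan et al., 2020). Section A.4 derives the remaining results.

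We use three elementary facts.

- Since $\max_i\alpha_i\le\log M(\alpha,a)$ and $M(0,a)\le k$, we have $0\le U\le\log k$.
- The function $U$ is concave in $\pi$, hence continuous on the open simplex.
- Replacing $a_i$ by $(a_i,\varepsilon e_i)$, where the $e_i$ are orthonormal, makes the points affinely independent. It does not decrease $M$ or $U$, because an integral of a maximum is at least the maximum of the integrals.

## A.1 Likelihood pairs

*Proof of Proposition 1.* Every rule satisfies $\sum_ie^{\alpha_i}p_i\le M(\alpha,a)$. By Jensen's inequality,
$$
\sum_i\pi_i\log(p_i/\pi_i)+\pi\cdot\alpha\le\log\sum_ie^{\alpha_i}p_i\le\log M(\alpha,a),
$$
which proves (a).

The objective defining $U$ is invariant under adding a constant to $\alpha$, and is at least $\max_i\alpha_i-\pi\cdot\alpha$. It therefore has a minimizer with $M=1$. Ties have measure zero, so $\partial_iM=e^{\alpha_i}p_i$. Stationarity gives $\pi_i=e^{\alpha_i}p_i$. Thus the masses are $\pi$, and
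$$
U=-\pi\cdot\alpha=\sum_i\pi_i\log(p_i/\pi_i).
$$

We have $\nu^a=e^\psi\varphi$, where $\psi=\max_i\{\alpha_i+\langle x,a_i\rangle-|a_i|^2/2\}$ is Lipschitz. The cells are polyhedra, so the pair is admissible. Moreover,
$$
\delta(\nu^a)=\int\big(\tfrac12|\nabla\psi|^2-\psi\big)\nu^a=-\pi\cdot\alpha+\sum_i\int_{\Omega_i^a}\langle a_i,\nabla\nu^a\rangle .
$$
The outward normal of $\Omega^a_i$ along its interface with $\Omega^a_j$ is $(a_j-a_i)/d_{ij}$. By the divergence theorem, the last sum equals $-\sum_{i<j}d_{ij}A^a_{ij}$. This proves (1). ∎

## A.2 Lemmas

Lemma 1 shows that the same weights govern the curvature of $U$ in $\pi$ and its dependence on the configuration. Part (b) is the finite-signal counterpart of the Gram matrix concavity mentioned in Section 1.1.

**Lemma 1.** Let $a$ be affinely independent. Then $u(s,\pi)=U(\pi,\sqrt s\,a)$ is smooth for $s>0$ and positive $\pi$. For each $\pi$ there are symmetric weights $\lambda_{ij}\ge0$ with the following properties.

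(a) If $\sum_iv_i=0$, then
$$
-\nabla_\pi^2U(v,v)=\max_{\xi\in\mathbb R^k:\ \pi\cdot\xi=0}\Big\{2\xi\cdot v-\sum_i\pi_i\xi_i^2-\sum_{i<j}\lambda_{ij}(\xi_i-\xi_j)^2\Big\}.
$$

(b) Every configuration $a'$ satisfies
$$
U(\pi,a')\le U(\pi,a)+\tfrac12\sum_{i<j}\lambda_{ij}(d_{ij}'^{\,2}-d_{ij}^2).
$$

*Proof.* Let $S=(d_{ij}^2)$ and $X_i=\langle Z,a_i\rangle$. For $c\in\mathbb R^k$, put
$$
q_i(S,c)=\mathbb P(X_j-c_j\le X_i-c_i\text{ for all }j).
$$
This is a nondegenerate Gaussian distribution function of $(c_j-c_i)_{j\ne i}$, with covariance entries $(S_{ij}+S_{il}-S_{jl})/2$. It is positive and smooth in $(S,c)$. It is log-concave in $c$, because marginals of log-concave functions are log-concave (Prékopa, 1973).

For $j\ne i$, let $f_{ij}=\partial q_i/\partial c_j$. Then
$$
f_{ij}(c)=\frac{\varphi\big((c_j-c_i)/\sqrt{S_{ij}}\big)}{\sqrt{S_{ij}}}\ \mathbb P\big(X_l-c_l\le X_i-c_i\text{ for all }l\ne i,j\ \big|\ X_j-c_j=X_i-c_i\big).
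$$
Hence $f_{ij}=f_{ji}$. The conditional probability is a Gaussian distribution function of a linear function of $c$, so it is log-concave. It follows that
$$
\{\nabla\log f_{ij}(c)-\nabla\log f_{ij}(c')\}\cdot(c-c')\le-\frac{\{(c_j-c_i)-(c'_j-c'_i)\}^2}{S_{ij}}.\tag{3}
$$

*Part (a).* Let $C^0$ be the matrix with entries $c^0_{ij}=S_{ij}/2+\alpha_i-\alpha_j$ and rows $c^0_{i\cdot}$. The likelihood rule with weights $e^{\alpha_i}$ has $p_i=q_i(S,c^0_{i\cdot})$. Thus $M=\sum_ie^{\alpha_i}p_i$ is smooth, and $\partial_iM=e^{\alpha_i}p_i$.

At the minimizing $\alpha$, define
$$
\lambda_{ij}=-\frac{\partial_i\partial_jM}{M}=\frac{\pi_if_{ij}(c^0_{i\cdot})}{q_i(S,c^0_{i\cdot})}\qquad(i\ne j).\tag{4}
$$
The Hessian of $\log M$ is the quadratic form
$$
\sum_i\pi_i\xi_i^2-(\pi\cdot\xi)^2+\sum_{i<j}\lambda_{ij}(\xi_i-\xi_j)^2,
$$
which is positive definite modulo constants. The implicit function theorem gives smoothness of $u$. Since $-U$ is the Legendre transform of $\log M$, its Hessian is the dual form. This proves (a).

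*Part (b).* By adding coordinates $\varepsilon e_i$ and letting $\varepsilon\downarrow0$, we may assume that $a'$ is affinely independent. Let $S'$ be its squared distance matrix. For a matrix $C$ with zero diagonal, define
$$
F(T,C)=\sum_i\pi_i\log q_i(T,c_{i\cdot}),\qquad V(T,G)=\max_{C+C^\top=G}F(T,C).
$$
Consider the path
$$
T_\theta=(1-\theta)S'+\theta S,\qquad G_\theta=(S'+T_\theta)/2,\qquad 0\le\theta\le1 .
$$
Each $T_\theta$ comes from an affinely independent configuration. If a feasible $C$ tends to infinity, some entry tends to $-\infty$, and so $F\to-\infty$ uniformly in $\theta$. The maximum is therefore attained, and $V(T_\theta,G_\theta)$ is continuous. We show that it is nondecreasing.

Fix $\theta\in(0,1)$ and write $T=T_\theta$, $G=G_\theta$. Take a maximizer $C$, and compute $q_i$ and $f_{ij}$ at $T$. Stationarity under antisymmetric changes of $C$ shows that
$$
\mu_{ij}=\pi_if_{ij}(c_{i\cdot})/q_i(T,c_{i\cdot})
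$$
is symmetric in $i,j$. Write $F'[D]$ for the derivative of $F$ in its first argument in direction $D$. Differentiating $F(r^2T,rC)=F(T,C)$ at $r=1$ gives
$$
2F'[T]=-\sum_{i<j}\mu_{ij}G_{ij}.\tag{5}
$$

The derivative of a Gaussian distribution function in a covariance direction $B$ is $\frac12\sum_{j,l} B_{jl}\partial_j\partial_l$ applied to that function (Plackett, 1954). For $q_i$ and the direction $G$, we have $B_{jl}=(G_{ij}+G_{il}-G_{jl})/2$. This is the symmetric part of $R_{jl}=c_{il}-c_{jl}+c_{ji}$.

Now $R_{ji}=0$, and $f_{ij}$ is invariant under adding a constant to its argument. The derivative of $q_i$ is therefore
$$
\tfrac12\sum_{j\ne i}\nabla f_{ij}(c_{i\cdot})\cdot(c_{i\cdot}-c_{j\cdot}).
$$
Summing over $i$, and using the symmetry of $\mu$ and $f$ together with (3), we obtain
$$
2F'[G]=\sum_{i<j}\mu_{ij}\{\nabla\log f_{ij}(c_{i\cdot})-\nabla\log f_{ij}(c_{j\cdot})\}\cdot(c_{i\cdot}-c_{j\cdot})\le-\sum_{i<j}\mu_{ij}\frac{G_{ij}^2}{T_{ij}}.\tag{6}
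$$

At $\theta+\eta$, the matrix $C+\eta(S-S')/4$ is feasible. Also $\theta(S-S')=2(T-G)$. By (5) and (6), $\theta$ times the lower right derivative of $V(T_\theta,G_\theta)$ is at least
$$
2F'[T]-2F'[G]+\sum_{i<j}\mu_{ij}(T_{ij}-G_{ij})\ \ge\ \sum_{i<j}\mu_{ij}\frac{(T_{ij}-G_{ij})^2}{T_{ij}}\ \ge\ 0 .
$$
This proves monotonicity. Hence
$$
U(\pi,a')-H(\pi)\le V(S',S')\le V\Big(S,\frac{S+S'}2\Big)\le F(S,C^0)+\frac12\sum_{i<j}\lambda_{ij}(S'_{ij}-S_{ij}).
$$
The first inequality uses the likelihood rule of $a'$. The last uses the tangent plane at $C^0$ of the concave function $F(S,\cdot)$, whose gradient is given by (4). Since $F(S,C^0)=U(\pi,a)-H(\pi)$, this proves (b). ∎

Lemma 2 turns Lemma 1 into a differential inequality. Below, $D(\cdot\,\|\,\cdot)$ denotes relative entropy.

**Lemma 2.** Let $a$ and $u$ be as in Lemma 1. Let $J\sim\pi$ be jointly distributed with a centered, square integrable $W\in\mathbb R^n$ for which $K=D(W\|Z)<\infty$. Put $v^r_i=\mathbb E[W_r1\{J=i\}]$. Then
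$$
s\,\partial_su-\tfrac12\sum_{r=1}^n\nabla^2_\pi u(v^r,v^r)\ \le\ u+K .
$$

*Proof.* Let $\lambda_{ij}$ be the weights for $\sqrt s\,a$. Lemma 1(b), applied to $a'=\sqrt{s'}\,a$, bounds $u(s',\pi)$ by an affine function of $s'$ with equality at $s'=s$. Therefore $s\,\partial_su=\frac12\sum_{i<j}\lambda_{ij}\,s\,d_{ij}^2$.

Take $\xi_1,\dots,\xi_k\in\mathbb R^n$, and let $g$ be the density of $W$. For every $\alpha$, Jensen's inequality gives
$$
\mathbb E\log\frac{e^{\alpha_J}\varphi(W-\xi_J)}{g(W)}\le\log M(\alpha,\xi).
$$
Expanding the left side, minimizing over $\alpha$ and applying Lemma 1(b), we obtain
$$
\mathbb E\langle W,\xi_J\rangle-\tfrac12\sum_i\pi_i|\xi_i|^2-K\le U(\pi,\xi)\le u+\tfrac12\sum_{i<j}\lambda_{ij}|\xi_i-\xi_j|^2-s\,\partial_su .
$$
Move the terms involving $\xi$ to the left and maximize subject to $\sum_i\pi_i\xi_i=0$. Lemma 1(a), applied to each coordinate, gives the result. ∎

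Lemma 3 describes $U$ at small signal.

**Lemma 3.** Fix a configuration $a$.

(a) There is a constant $C$ such that $U(\pi,\varepsilon a)\le C\varepsilon(1-\max_i\pi_i)^{1/2}$ for all $\pi$ and all $0<\varepsilon\le1$.

(b) If $\pi^\varepsilon\to\Phi(r)e_i+\Phi(-r)e_j$ as $\varepsilon\downarrow0$, where $i=j$ is allowed, then $\limsup U(\pi^\varepsilon,\varepsilon a)/\varepsilon\le d_{ij}\varphi(r)$.

*Proof.* (a) Let $\pi_i$ be the largest entry. For $t>0$, choose $\alpha_i=0$ and $\alpha_j=-\varepsilon t$ for $j\ne i$. Put $Y_j=\varepsilon(\langle Z,a_j-a_i\rangle-\varepsilon d_{ij}^2/2-t)$. Then
$$
M(\alpha,\varepsilon a)\le1+\sum_{j\ne i}\mathbb E(e^{Y_j}-1)_+ .
$$
Use $(e^y-1)_+\le e^yy_+$, a Gaussian change of mean, and $(x-t)_+\le x^2/(4t)$. These give
$$
\mathbb E(e^{Y_j}-1)_+\le\varepsilon\,\mathbb E(d_{ij}Z_1+\varepsilon d_{ij}^2/2-t)_+\le C'\varepsilon/t .
$$
Hence $U\le kC'\varepsilon/t+\varepsilon t(1-\pi_i)$. Optimizing over $t$ proves (a).

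(b) Choose $\alpha=\varepsilon\beta$ with $\beta$ fixed. The upper limit is then at most
$$
\mathbb E\max_l\{\langle Z,a_l\rangle+\beta_l\}-\Phi(r)\beta_i-\Phi(-r)\beta_j .
$$
Take $\beta_i=rd_{ij}$ and $\beta_j=0$, and send the other entries to $-\infty$. The bound tends to $d_{ij}\{\mathbb E(r+Z_1)_+-r\Phi(r)\}=d_{ij}\varphi(r)$. ∎

## A.3 The deficit–perimeter inequality

*Proof of Theorem 1.* By adding coordinates $\varepsilon e_i$ and letting $\varepsilon\downarrow0$, we may assume that $a$ is affinely independent. In Steps 1 and 2 we make two further assumptions, which Step 3 removes:

- $\nu=e^\psi\varphi$, where $\psi$ is $\Lambda$-Lipschitz;
- the partition is polyhedral, meaning that the cell label is constant on each component of the complement of finitely many hyperplanes.

*Step 1: a monotone quantity.* Let $P_sg(y)=\mathbb Eg(y+\sqrt sZ)$ and $\Box=\frac12\Delta_y-\partial_s$. Define
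$$
Q=P_se^\psi,\qquad \pi_i(s,y)=\frac{P_s(e^\psi1_{\Omega_i})}{Q},\qquad \mathcal E=P_s(\psi e^\psi)-Q\log Q .
$$
We evaluate $u$ at $(s,\pi(s,y))$, and $\partial_su$ denotes the derivative in its first argument. Since $\Box Q=\Box(Q\pi_i)=0$, the chain rule gives
$$
\Box(Qu)=Q\Big\{\tfrac12\sum_r\nabla_\pi^2u(\partial_{y_r}\pi,\partial_{y_r}\pi)-\partial_su\Big\},\qquad \Box\mathcal E=-\frac{|\nabla Q|^2}{2Q}.\tag{7}
$$

Fix $(s,y)$. Let $X$ have density $e^\psi/Q$ with respect to $N(y,s\,\mathrm{Id})$. Let $J$ be its cell label, and put $W=(X-\mathbb EX)/\sqrt s$. Differentiation under the integral gives
$$
\mathbb EX-y=s\,\nabla Q/Q,\qquad \mathbb E[W1\{J=i\}]=\sqrt s\,\nabla\pi_i .
$$
Also,
$$
K=D(W\|Z)=D\big(X\,\|\,N(y,s\,\mathrm{Id})\big)-\frac{|\mathbb EX-y|^2}{2s}=\frac{\mathcal E+s\,\Box\mathcal E}{Q}.
$$
Lemma 2 and (7) now yield $-s\,\Box(Qu)\le Qu+\mathcal E+s\,\Box\mathcal E$. Equivalently,
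$$
\Box\Psi\ge0,\qquad\text{where }\ \Psi=\frac{Qu+\mathcal E}{s}.
$$

Gross's inequality for $N(y,s\,\mathrm{Id})$ gives $0\le\mathcal E\le\frac s2P_s(|\nabla\psi|^2e^\psi)$. Together with $0\le u\le\log k$, this shows that $0\le\Psi\le Ce^{\Lambda|y|}/s$ for $s\le1$.

Let $B$ be a standard Brownian motion. By Itô's formula, $\Psi(1-t,B_t)$ is a local submartingale on $[0,1-s]$. The growth bound makes it a true submartingale. Since $\Psi(1,0)=U(\pi,a)+\int\psi\,\nu$, we obtain
$$
U(\pi,a)+\int\psi\,\nu\ \le\ \frac1s\,\mathbb E(Qu)(s,B_{1-s})+\frac12\int|\nabla\psi|^2\nu .
$$
That is,
$$
U(\pi,a)\le\delta(\nu)+\frac1s\,\mathbb E(Qu)(s,B_{1-s})\qquad(0<s<1).\tag{8}
$$

*Step 2: the limit $s\downarrow0$.* Split the last integral according to the hyperplane nearest to $y$. On the part belonging to a hyperplane $L$ with unit normal $\omega$, write $y=z+\sqrt s\,r\omega$ with $z\in L$. Then $dy=\sqrt s\,dr\,d\mathcal H^{n-1}(z)$. The integrand becomes
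$$
\varphi_{1-s}(y)\,Q(s,y)\,u/\sqrt s,\tag{9}
$$
where $\varphi_{1-s}$ is the density of $B_{1-s}$.

The label is constant on the ball of radius $\sqrt s\,|r|$ about $y$. Hence
$$
1-\max_i\pi_i(s,y)\le\frac{\mathbb E[e^{\Lambda|Z|}1\{|Z|\ge|r|\}]}{\mathbb Ee^{-\Lambda|Z|}}\le Ce^{-r^2/4}.
$$
Let $z_0$ be the point of $L$ nearest to the origin, so that $|y|\ge|z-z_0|$. For $s\le1/2$, Lemma 3(a) bounds (9) by the integrable function $Ce^{-r^2/8}e^{-|z-z_0|^2/4}$.

Almost every $z\in L$ lies on no other hyperplane. For such $z$, let $i$ and $j$ be the labels on the sides $\omega$ and $-\omega$. For fixed $r$, as $s\downarrow0$,
$$
\pi(s,y)\to\Phi(r)e_i+\Phi(-r)e_j,\qquad \varphi_{1-s}(y)Q(s,y)\to\nu(z).
$$
By Lemma 3(b), the upper limit of (9) is at most $\nu(z)d_{ij}\varphi(r)$. The reverse Fatou lemma, followed by integration in $r$ and summation over $L$, gives
$$
\limsup_{s\downarrow0}\frac1s\,\mathbb E(Qu)(s,B_{1-s})\le\sum_{i<j}d_{ij}A_{ij}.
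$$
With (8), this proves (2) under the two extra assumptions.

*Step 3: approximation.* First keep $\psi$ Lipschitz, so that $\nu$ is bounded and uniformly continuous, and let $\Omega$ be general. Assign label $1$ to all points outside a ball of radius $R$. As $R\to\infty$, the masses converge and the added weighted perimeter tends to zero. We may therefore assume that $\chi=\sum_ie_i1_{\Omega_i}$ has finite total variation.

For such a partition, Braides et al. (2017) construct polyhedral partitions $\chi_m\to\chi$ in $L^1_{\rm loc}$ and $C^1$ diffeomorphisms $\tau_m$. These satisfy $\tau_m-\mathrm{id}\to0$ in $W^{1,\infty}$, and the total variation of $\chi\circ\tau_m-\chi_m$ tends to zero.

By the area formula, the interface measures $A_{ij}$ of $\chi\circ\tau_m$ converge to those of $\chi$. A jump $e_i-e_j$ determines the pair $\{i,j\}$. Hence the $(i,j)$ interfaces of $\chi_m$ and $\chi\circ\tau_m$ differ by a set whose $\mathcal H^{n-1}$ measure tends to zero. Continuity of $U$ in $\pi$ gives (2) for $\Omega$.

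Finally, let $h$ be as in Assumption 1. Take smooth compactly supported cutoffs $0\le\zeta_m\le1$, with $\zeta_m\to1$ pointwise and $\|\nabla\zeta_m\|_\infty\to0$. Let $h_m$ be $\zeta_mh+1/m$, normalized in $L^2(\varphi)$. Then $\log h_m$ is Lipschitz, and $h_m\to h$ in the Gaussian Sobolev space $H^1$.

The masses and the $A_{ij}$ converge by dominated convergence. Fatou's lemma for the entropy gives $\limsup_m\delta(h_m^2\varphi)\le\delta(\nu)$. Passing to the limit completes the proof. ∎

## A.4 Consequences

*Proof of Theorem 2.* Equation (1) and Theorem 1 give
$$
U_d=\delta_d+dA_d,\qquad U_r\le\delta_d+rA_d\qquad(r,d>0).\tag{10}
$$
Since $U_d$ is smooth in $d$, it follows that $A_d$ is its derivative and that $\delta_d$ is continuous.

As $d\downarrow0$, Lemma 3(a) gives $0\le\delta_d\le U_d\to0$. Proposition 1 gives $U_d\le H(\pi)$. As $d\to\infty$, all success probabilities of the nearest-mean rule tend to one, so $U_d\to H(\pi)$. By (10), $dA_d\le2(U_d-U_{d/2})\to0$, and hence $\delta_d\to H(\pi)$. Thus $\delta_d$ takes every value in $(0,H(\pi))$.

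If $\delta(\nu)\le\delta_d$, Theorem 1 gives
$$
d\operatorname{Per}_\nu(\Omega)\ge U_d-\delta_d=dA_d .
$$
The likelihood pair attains equality whenever $\mathbb R^n$ contains the simplex. The formula with the maximum follows from (10). For $b\ge H(\pi)$, use $\delta_d\le H(\pi)$ and $A_d\to0$. This proves (a).

For (b), take the simplex $a$ of side one, translated so that $\sum_i\pi_ia_i=0$. Then $\sum_i\pi_i|a_i|^2=(1-\sum_i\pi_i^2)/2$. Jensen's inequality gives
$$
\log M(\alpha,ra)\ge\mathbb E\max_i\{\alpha_i+r\langle Z,a_i\rangle-r^2|a_i|^2/2\}.
$$
Therefore $U_r\ge rI_k(\pi)-r^2(1-\sum_i\pi_i^2)/4$. By Theorem 1,
$$
\operatorname{Per}_\nu(\Omega)\ge I_k(\pi)-\frac r4\Big(1-\sum_i\pi_i^2\Big)-\frac{\delta(\nu)}r .
$$
Optimizing over $r$ proves (b).

For (c), take uniform $\pi$ and $a_i=de_i/\sqrt2$. Put $T_k=\max_{i\le k}Z_i$. By symmetry and convexity,
$$
I_k(\pi)=\mathbb ET_k/\sqrt2,\qquad U_d=\log\mathbb Ee^{dT_k/\sqrt2}-d^2/4 .
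$$
The centered Gaussian maximum $T_k-\mathbb ET_k$ tends to zero in probability. Gaussian concentration bounds its moment generating function by $e^{t^2/2}$, uniformly in $k$. Hence $U_d-dI_k(\pi)\to-d^2/4$ for each $d>0$.

Apply (10) with $r=d\pm\eta$, let $k\to\infty$, and then let $\eta\downarrow0$. We obtain $A_d-I_k(\pi)\to-d/2$ and $\delta_d\to d^2/4$. Thus $\{I_k(\pi)-A_d\}/\sqrt{\delta_d}\to1$, which proves (c). ∎

*Proof of Theorem 3.* Apply Theorem 1 to the pair $(\nu^a,\Omega^a)$ and the configuration $a'$. Subtracting (1) gives
$$
U(\pi,a')\le U(\pi,a)+\sum_{i<j}A^a_{ij}(d'_{ij}-d_{ij}).\tag{11}
$$
Proposition 1 turns (11) into (a). Averaging (11) over the $a^{(l)}$ proves (b). In (c), transitivity on points makes a constant $\alpha$ optimal. Transitivity on neighbor pairs makes their weights $A^a_{ij}$ equal. The right side of (a) is then at most zero. ∎

*Proof of Proposition 2.* (a) The nearest-mean rule for a rectangle with sides $\varepsilon x$ and $\varepsilon y$ has success probability
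$$
\Phi(\varepsilon x/2)\Phi(\varepsilon y/2)=\tfrac14+\tfrac14\varepsilon(x+y)\varphi(0)+O(\varepsilon^2).
$$
For $x\ne y$, the power mean $m$ of order $r<1$ is less than $(x+y)/2$. For small $\varepsilon$, the rectangle therefore outperforms the square of side $\varepsilon m$.

(b) We use a configuration with many coincident means, as in Steiner (1994). Put $d=k^{-1/2}$. Place $k-1$ means at the origin and one at distance $kd/2$, so that the average distance is $d$. A rule that chooses only between the distant mean and one fixed index at the origin has $\sum_ip_i'=2\Phi(\sqrt k/4)\to2$.

For the regular simplex of side $d$, Jensen's inequality with $t=\sqrt{2\log k}$ gives
$$
kp\le\mathbb Ee^{dT_k/\sqrt2}\le(ke^{t^2/2})^{d/(\sqrt2\,t)}=e^{d\sqrt{\log k}}\to1 .
$$
For large $k$, the first configuration therefore has the larger average success probability. ∎
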